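\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb}

\newtheorem{thrm}{Theorem}
\newtheorem{lmm}[thrm]{Lemma}

\newcommand{\oone}{$\Omega_1$}
\newcommand{\otwo}{$\Omega_2$}
\newcommand{\othr}{$\Omega_3$}
\newcommand{\tg}{\tilde\gamma}

\begin{document}

\title{Linearly Many Extra Crossings are Needed for Each Knot Type}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that there is a constant $\varepsilon>0$ such that, for all large $n$, every knot type, including the unknot, has an $n$-crossing diagram that cannot be reduced to a minimal diagram without passing through more than $(1+\varepsilon)n$ crossings. This remains true if the Reidemeister moves are supplemented by all moves supported in a disc that meets at most $\varepsilon n$ edges. We also show that every knot type has exponentially many $n$-crossing diagrams no two of which can be joined within these bounds.
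\end{abstract}

\maketitle

\section{Introduction}

By Reidemeister's theorem \cite{Re}, any two diagrams of a knot are joined by a sequence of the moves \oone, \otwo, and \othr. The theorem does not say how large the diagrams along the way must be. We draw diagrams on $S^2$, up to isotopy, so our lower bounds also hold in the plane. We write $c(D)$ for the number of crossings of $D$. Two diagrams differ by a {\em move of size $t$} if they agree outside a closed disc with boundary transverse to them, the disc meets at most $t$ edges of each, and the two tangles in the disc are related by Reidemeister moves inside it. Each Reidemeister move is a move of size $9$. A {\em $t$-sequence from $D$} is a sequence of diagrams starting at $D$ in which consecutive terms differ by a move of size $t$ and every term has at most $c(D)+t$ crossings.

Goeritz \cite{Go} found a diagram of the unknot that must gain crossings before it can be untangled. Hagge \cite{Ha}, continuing work of \"Ostlund \cite{Oe}, constructed diagrams of every knot type that keep their shape until an \otwo-move is made. How many extra crossings can be needed is a basic question about simplifying diagrams \cite[Question 1]{Bu}. For an $n$-crossing diagram of the unknot, $O(n^2)$ suffice by Dynnikov's theorem \cite{Dy}, and Lackenby \cite{La} has given a polynomial bound for each knot type. The best lower bound for the unknot that we know of in the literature is three, obtained by Burton et al.\ \cite{Bu} through exhaustive search. Much stronger growth was asserted in \cite{KL}, but \cite{Bu} points out that no proof is given there. Lunel, de Mesmay, and Spreer \cite{LMS} record the folklore conjecture that the number is unbounded, and they prove a lower bound of order $\sqrt n$ for splitting certain links built from torus knots. We prove a lower bound of order $n$ for the unknot and for every other knot type, with a constant independent of the type, and we prove it for $\varepsilon n$-sequences. We then construct $2^{\varepsilon n}$ diagrams of each knot type that are separated from one another by the same barrier.

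Several ingredients are borrowed. Our examples contain a braid followed by its inverse, as do those of \cite{Go} and \cite{Bu}. As in \cite{LMS}, we account for almost all crossings by an invariant, so that few are left for any other purpose. Removing crossings by lifting a diagram to a cover is an idea of Turaev \cite{Tu} and Manturov \cite{Ma}, and Stoimenow \cite{St} has used Bennequin's inequality to control almost positive diagrams. What we add is a branched cover whose branch points are protected by the diagram itself. We do not know whether more than linearly many extra crossings are ever needed. Our results do not cover pass moves, for which see \cite{HL}.

\section{Main Theorem}

The argument runs as follows. We place four points at the bottoms of four deep tangles, called wells, and lift the diagram to a cover branched over these points. The lifts form nontrivial links even when the knot is trivial, and their types cannot change unless a lift crosses a critical point. We show that if there are few extra crossings, these links force each of the four points to be surrounded by many cycles of edges. Inside such a cycle all strands lie on the unbranched sheet. So we can always move the branch points out of the way of the next move, and the link types never change. We then build such diagrams for every knot type, and finally vary the construction to get exponentially many.

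Draw $22$ radial strands in an annulus and call them {\em legs}. Number them cyclically by $\mathbb Z/22$, and orient the even legs inward and the odd legs outward. A {\em column} is a pair of legs $(p,p+1)$. Divide the annulus into $2k$ concentric rows. In every second row, put a {\em clasp}, that is, a full twist with two crossings, in each column $(p,p+1)$ with $p$ even. In the remaining rows do the same for $p$ odd. Give all crossings the same sign. The result is a {\em wall}. It has $2k$ crossings in each column and $44k$ in all.

In the inner disc, join each even leg $p$ to the leg $p+5$, with arbitrary crossings. The resulting tangle is a {\em well of depth $k$}, and its {\em sign} is that of the crossings of its wall. A well has $11$ {\em arcs}, each containing two legs. If the arc through leg $2i$ is numbered $i\in\mathbb Z/11$, then the columns $(2i,2i+1)$ and $(2i-1,2i)$ are formed by the arcs $\{i,i-2\}$ and $\{i,i-3\}$. No sum of three numbers from $\{\pm2,\pm3\}$ vanishes modulo $11$. Hence:
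\begin{itemize}
\item[$(*)$] each column is formed by two different arcs, two arcs share at most one column, and no three arcs pairwise share columns.
\end{itemize}

Let $D$ be an oriented knot diagram, given by an immersion $\gamma\colon S^1\to S^2$. A {\em passage} is a point $s\in S^1$ that maps to a crossing, and $s'$ denotes the other passage of that crossing. An {\em edge} is a closed interval of $S^1$ between consecutive passages, or its image. A {\em marking} of $D$ consists of
\begin{itemize}
\item four distinct points $q_1,\dots,q_4\in S^1$ that are not passages,
\item a threefold branched covering $R\colon\Sigma\to S^2$, with $\Sigma$ a sphere, having four simple critical points, one over each $\gamma(q_j)$,
\item a closed lift $\tg\colon S^1\to U$ of $\gamma$ to the universal cover $U$ of the complement in $\Sigma$ of the critical points.
\end{itemize}
The surface $U$ is a plane, and the deck group $G$ is free of rank three. The composite map $F\colon U\to S^2$ is a local diffeomorphism, and it is a covering over the complement of the points $\gamma(q_j)$. Use $F$ to pull back the orientation and the crossing information. Since $G$ acts freely, for each finite set $S\subset G$ the curves $g\tg$ with $g\in S$ form an oriented link diagram in the plane. We denote it by $L(S)$.

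\begin{thrm}
\label{main}
There is a constant $\delta\in(0,\frac12]$ with the following property. Let $e=\delta^2k\geq1$, and let $D_0$ be a marked diagram satisfying these conditions:
\begin{enumerate}
\item There are disjoint discs $W_1,\dots,W_4$, each meeting $D_0$ in a well of depth $k$, and $\gamma(q_j)$ lies in the inner disc of $W_j$.
\item There are discs $\widetilde W_j\subset U$ that $F$ maps homeomorphically onto the $W_j$, and elements $x_a\in G$, indexed by the $44$ arcs and freely generating a subgroup, such that $x_a\tg(a)\subset\widetilde W_j$ for each arc $a$ of $W_j$.
\item The number $c_0$ of crossings outside the four walls is at most $e$.
\end{enumerate}
Then every diagram $D$ in an $e$-sequence from $D_0$ has a marking for which each $L(S)$ has the same link type as it has for $D_0$. Moreover, $c(D)\geq c(D_0)-2c_0$.
\end{thrm}

The proof uses Lemmas \ref{inside} through \ref{renew}. Fix $D_0$. All markings in the proof have the same $\Sigma$, the same critical points, and the same $U$ and $G$. We begin with the vocabulary needed to recognize pieces of the walls in an arbitrary marked diagram.

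A passage $s$ has {\em type} $g\in G$ if $\tg(s)=g\tg(s')$. In that case $s'$ has type $g^{-1}$. A passage has at most one type, and may have none. The curve $g\tg$ crosses $h\tg$ at the point $g\tg(s)$ exactly when $s$ has type $g^{-1}h$.

If leg $p$ of a well lies on the arc $a$ and leg $p\pm1$ lies on the arc $b$, put $p^{\pm}=x_a^{-1}x_b$. We call $p^+$ and $p^-$ the {\em letters} of the leg, and note that $(p^+)^{-1}=(p+1)^-$. In $D_0$ they are the types of the passages on that leg. By $(*)$ and the freeness of the $x_a$, the $176$ letters are distinct and nontrivial, and $g^{-1}h$ is not a letter when $g$ and $h$ are letters. Let $G_j$ be the subgroup generated by the $x_a$ with $a$ an arc of $W_j$.

A crossing is {\em regular} if the types of its passages are letters and its sign is the sign of the well these letters belong to. An edge with both ends at regular crossings is {\em plain} if its ends have the same type, and {\em mixed} if their types are the two letters of one leg. In either case the edge {\em belongs} to the corresponding leg. All other edges are {\em stray}. A mixed edge is {\em transverse} if the strands that meet it at its two ends both cross from left to right, or both cross from right to left.

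We regard a Seifert circle as a cycle of edges, in which the edge ending at $s$ is followed by the edge starting at $s'$. If an edge starts with type $p^{\pm}$, then the next edge starts with type $(p\mp1)^{\pm}$ if the first is mixed, and with type $(p\pm1)^{\mp}$ if the first is plain. Hence:
\begin{itemize}
\item[$(\dagger)$] a Seifert circle without stray edges has an even number of plain edges. If it has none, its edges run cyclically through the legs of one well, and its length is a multiple of $22$.
\end{itemize}
A {\em layer} is a Seifert circle made of exactly $22$ edges, all mixed and transverse. It has one edge for each leg and one crossing for each column of some well $W_j$, so it is a simple closed curve. We call it a {\em $j$-layer}. In $D_0$, the pieces of the legs between two consecutive rows of a wall form a layer, because neighboring legs have opposite orientations.

Given a layer $\lambda$, lift each edge that belongs to a leg of the arc $a$ by means of $x_a\tg$. By the definition of type, these lifts fit together into a simple closed curve $\tilde\lambda$. Let $\widetilde\Delta\subset U$ be the closed disc it bounds, and call $\Delta=F(\widetilde\Delta)$ the {\em inside} of $\lambda$.

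\begin{lmm}
\label{inside}
Let $\lambda$ be a $j$-layer of a marked diagram.
\begin{enumerate}
\item $F$ maps $\widetilde\Delta$ homeomorphically onto a disc $\Delta$ bounded by $\lambda$.
\item The preimage under $\gamma$ of the interior of $\Delta$ consists of open intervals $I_a(\lambda)$, one for each arc $a$ of $W_j$. The interval $I_a(\lambda)$ runs between the two edges of $\lambda$ that belong to the legs of $a$, and $x_a\tg$ maps it into $\widetilde\Delta$.
\item Every passage that maps into $\Delta$ has a type in $G_j$. If $i\neq j$, then $\Delta$ is disjoint from the inside of every $i$-layer.
\end{enumerate}
\end{lmm}

\begin{proof}
Since $F$ is a local homeomorphism, $F^{-1}(\lambda)\cap\widetilde\Delta$ is a finite union of disjoint circles, one of which is $\tilde\lambda$. Let $Q$ be the component of its complement in $\widetilde\Delta$ adjacent to $\tilde\lambda$. Then $F$ is a proper local homeomorphism from $Q$ to one of the two open discs bounded by $\lambda$, and hence a homeomorphism. So $Q$ is simply connected, and it is the whole interior of $\widetilde\Delta$. This proves (1).

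The set $\gamma^{-1}(\lambda)$ is the disjoint union of the $22$ edges of $\lambda$. Since these are transverse, $\gamma$ passes from one side of $\lambda$ to the other along each of them. Suppose it enters $\Delta$ along an edge belonging to a leg of $a$, and next leaves along an edge belonging to a leg of $b$. By uniqueness of lifts, $x_a\tg$ stays in $\widetilde\Delta$ in between. It therefore agrees with $x_b\tg$ on the second edge, and so $a=b$. This proves (2).

If $s\in I_a(\lambda)$ and $s'\in I_b(\lambda)$, then $x_a\tg(s)=x_b\tg(s')$ by (1) and (2). So $s$ has a type in $G_j$, as do the passages on $\lambda$. It follows that an $i$-layer has no crossing in $\Delta$, and therefore misses $\Delta$. Likewise $\lambda$ misses the inside of that layer. Two discs each missing the boundary of the other are disjoint.
\end{proof}

Let $a_j$ be the arc that contains $q_j$ in $D_0$. In any marked diagram, we say that a $j$-layer $\lambda$ {\em guards} $q_j$ if $q_j\in I_{a_j}(\lambda)$. In $D_0$ each $q_j$ is guarded by at least $2k-1$ layers. We use two operations on marked diagrams.

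The first is a {\em lifted move}. Suppose a move takes place in a disc $V$ that contains no $\gamma(q_j)$. Keep the parametrization outside $V$, and keep $R$. The disc $V$ is evenly covered by $F$, so each new strand in $V$ can be lifted to the disc that contained the lift of the old strand. Each $L(S)$ changes by Reidemeister moves inside finitely many lifts of $V$. Passages outside $V$ keep their types.

The second is a {\em slide}. Suppose that every $q_i$ is guarded by some layer, that $\lambda$ guards $q_j$, and that $z\in I_{a_j}(\lambda)$ is not a passage. By Lemma~\ref{inside}, the only critical value in the inside $\Delta$ of $\lambda$ is $\gamma(q_j)$. So $R^{-1}(\Delta)$ consists of discs $\Delta_1$ and $\Delta_2$ on which $R$ has degrees one and two. The image of $\widetilde\Delta$ in $\Sigma$ misses the critical point, so it is $\Delta_1$. By Lemma~\ref{inside}(2), the image of $\tg$ in $\Sigma$ misses $\Delta_2$. Choose a diffeomorphism $\phi$ of $\Delta$ that is the identity near the boundary and takes $\gamma(q_j)$ to $\gamma(z)$. Replace $R$ by $\phi\circ R$ on $\Delta_2$, and replace $q_j$ by $z$. This gives a new marking with the same $\tg$. The diagrams $L(S)$, the types, the layers, and their insides do not change.

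Call a marked diagram {\em admissible} if it is obtained from $D_0$ by lifted moves and slides. The link type of each $L(S)$ is the same for all admissible diagrams. We need one more invariant, a based form of Milnor's triple linking number \cite{Mi}.

Let $H$ be the group generated by $X$, $Y$, and a central element $Z$, with $YX=XYZ$. Its elements have unique normal forms $X^\alpha Y^\beta Z^\mu$. Let $g\neq h$ be letters, and let $W_i$ be a well that neither belongs to. Traverse each of $\tg$, $g\tg$, and $h\tg$ once, starting at the parameter $q_i$. Start $g\tg$ with the label $X$, and whenever it passes under $h\tg$ at a crossing of sign $\sigma$, change its label $u$ to $Y^{-\sigma}uY^\sigma$. Label $h\tg$ in the same way, with the roles of $X$ and $Y$ exchanged. Whenever $\tg$ passes under $g\tg$ or $h\tg$, record $u^\sigma$, where $u$ is the label of the upper strand and $\sigma$ is the sign. Let $\Lambda_i(g,h)\in H$ be the product of these elements in order.

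\begin{lmm}
\label{milnor}
$\Lambda_i(g,h)$ is the same for all admissible diagrams.
\end{lmm}

\begin{proof}
The labels on $g\tg$ and $h\tg$ differ from $X$ and $Y$ by central elements. They therefore satisfy the Wirtinger relation at every crossing of $L(\{g,h\})$, including the self-crossings, and can fail to match only at the starting points. Over a disc that misses the starting points, they define a homomorphism to $H$ from the fundamental group of the complement of the tangle formed by $g\tg$ and $h\tg$. The contribution of a strand of $\tg$ in that disc is the image of its homotopy class, with its ends joined to a base point above the diagram. So a move in the disc changes neither this contribution nor the labels outside. This deals with lifted moves.

The product depends only on the crossings between different curves among the three, and on their order along each curve. Their types are $g^{\pm1}$, $h^{\pm1}$, and $(g^{-1}h)^{\pm1}$, none of which lies in $G_i$. By Lemma~\ref{inside}(3), a slide does not carry $q_i$ past any of them.
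\end{proof}

In Lemmas \ref{count} through \ref{renew}, $D$ is an admissible diagram with
\[
c(D)\leq176k+2e.
\]
The constants implied by $O(\cdot)$ are absolute, and in particular independent of $\delta$. Note that $1\leq e\leq\delta k=\sqrt{ek}$.

\begin{lmm}
\label{count}
$D$ has $O(e)$ irregular crossings, and each letter is the type of $2k+O(e)$ passages.
\end{lmm}

\begin{proof}
For a letter $g$, the sum of the signs of the passages of type $g$ is twice the linking number of $L(\{1,g\})$. Computing in $D_0$, we find that it is $\pm2k+O(e)$, with the sign of the well. So each of the $88$ pairs $\{g,g^{-1}\}$ accounts for at least $2k-O(e)$ regular crossings. The bound on $c(D)$ leaves room for only $O(e)$ more crossings.
\end{proof}

In particular $\tg$ has $O(e)$ self-crossings, and $g\tg$ crosses $h\tg$ only $O(e)$ times when $g$ and $h$ are distinct letters.

\begin{lmm}
\label{order}
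Let $g$ and $h$ be letters of different legs, and let $W_i$ be a well that neither belongs to. Cut $S^1$ at $q_i$. Then there is a point $z$, not a passage, such that all but $O(\delta k)$ passages of type $g$ lie on one side of $z$, and all but $O(\delta k)$ passages of type $h$ lie on the other. Consequently $D$ has $O(\delta k)$ stray edges.
\end{lmm}

\begin{proof}
We may assume that in $D_0$ the leg of $g$ comes before the leg of $h$. An {\em inversion} is a pair consisting of an under-passage of type $h$ and a later under-passage of type $g$. Let $\nu$ be the sum over all inversions of the product of the two signs. The product $\Lambda_i(g,h)$ has $O(k)$ factors, each of the form $X^{\pm1}Z^d$ or $Y^{\pm1}Z^d$ with $d=O(e)$. Hence its normal form has $\mu=\nu+O(ek)$.

In $D_0$ every inversion involves a crossing outside the walls, so $\mu=O(ek)$. By Lemma~\ref{milnor}, $\nu=O(ek)$ in $D$. All inversions between regular crossings contribute to $\nu$ with the same sign, and there are $O(ek)$ other inversions. So $D$ has $O(ek)$ inversions in all.

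Choose $z$ so that the number of under-passages of type $h$ before $z$ equals the number of under-passages of type $g$ after $z$. This is possible because the difference increases in steps of one from a nonpositive value to a nonnegative one. If the common number is $y$, then there are at least $y^2$ inversions, so $y=O(\delta k)$.

To include the over-passages, note that a closed curve with $O(e)$ crossings has $O(e)$ complementary regions, so all winding numbers of $g\tg$ are $O(e)$. Thus every subarc of $\tg$ has algebraic intersection number $O(e)$ with $g\tg$. Regular over-passages and regular under-passages of type $g$ contribute to this number with opposite signs, so on any interval their numbers differ by $O(e)$. The same holds for $h$, and the first assertion follows.

An edge with ends of types $g$ and $h$ either contains $z$ or has an end among the $O(\delta k)$ exceptions. There are boundedly many pairs $g,h$, and every other stray edge has an end at an irregular crossing.
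\end{proof}

Next we count Seifert circles. Suppose an oriented link diagram has $c$ crossings, writhe $w$, and $r$ Seifert circles. Let $\chi$ be the largest Euler characteristic of a Seifert surface for the link with no closed components. Then
\begin{equation}
\label{benn}
r-c\leq\chi\leq r-|w|.
\end{equation}
The first inequality comes from Seifert's algorithm. The second is Bennequin's inequality for closed braids \cite{Be}, combined with Yamada's theorem \cite{Ya} that any diagram can be turned into a closed braid with the same $r$ and $w$.

Let $S_j$ be the set of the $x_a$ with $a$ an arc of $W_j$.

\begin{lmm}
\label{seifert}
Let $g$ and $h$ be the two letters of a leg. Then each of $L(\{1,g\})$, $L(\{1,h\})$, and $L(\{1,g,h\})$ has $2k+O(e)$ Seifert circles, and $L(S_j)$ has $24k+O(e)$.
\end{lmm}

\begin{proof}
By Lemma~\ref{count}, these diagrams have $2k$, $2k$, $4k$, and $44k$ crossings up to an error $O(e)$, and in each of them all but $O(e)$ crossings have the same sign. So \eqref{benn} gives $r=\chi+c+O(e)$, and it suffices to prove the lemma for $D_0$.

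Each of the diagrams is a translate of a subdiagram of some $L(S_j)$. For $D_0$, the diagram $L(S_j)$ meets $\widetilde W_j$ in a copy of the well, and has $O(e)$ crossings outside the wall of this copy. So in each case only $O(e)$ Seifert circles are not contained in this wall. By $(*)$, the subdiagram has crossings in one column, in two neighboring columns, or in all columns. Smoothing a clasp gives a small circle, together with an arc on each side of it that joins the two legs. One column thus gives $2k-1$ circles. Two neighboring columns, whose clasps alternate, give only the $2k$ small circles. The whole wall gives $22k$ small circles and $2k-1$ layers.
\end{proof}

\begin{lmm}
\label{edges}
At most $2k+O(e)$ plain edges belong to each leg. All but $O(e)$ mixed edges are transverse.
\end{lmm}

\begin{proof}
Let $g$ and $h$ be the letters of a leg. A {\em $g$-lens} is a Seifert circle of $L(\{1,g\})$ consisting of one edge on $\tg$ and one on $g\tg$. This diagram has $4k+O(e)$ edges. Suppose $T$ of them do not lie on lenses. Apart from the $O(e)$ circles that pass through a self-crossing or through no crossing, each Seifert circle alternates between the two curves, so it is a lens or has at least four edges. Lemma~\ref{seifert} gives
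\[
2k\leq\frac{4k-T}2+\frac T4+O(e),
\]
so $T=O(e)$. Call a $g$-lens {\em clean} if its edge on $g\tg$ misses $h\tg$. Only $O(e)$ lenses fail to be clean, so all but $O(e)$ edges of $L(\{1,g\})$ lie on clean $g$-lenses. The same holds with $g$ and $h$ exchanged.

A plain edge of our leg lifts under $\tg$ to an edge of $L(\{1,g\})$ or of $L(\{1,h\})$. If that edge lies on a clean lens, then the lens is a Seifert circle of $L(\{1,g,h\})$. Different plain edges give different circles, so the first assertion follows from Lemma~\ref{seifert}.

Now let $f$ be a mixed edge of our leg, say from a passage of type $g$ to one of type $h$. It is the initial part of an interval $f_g$ that parametrizes an edge of $L(\{1,g\})$ on $\tg$, and the final part of an interval $f_h$ that parametrizes an edge of $L(\{1,h\})$ on $\tg$. Each of $f_g$ and $f_h$ determines $f$. So, with $O(e)$ exceptions, both lie on clean lenses. If $f_g\cap f_h\neq f$, then $f_g\cup f_h=S^1$. The passages of types $g$ and $h$ then lie in disjoint intervals, and the leg has at most two mixed edges. We may therefore assume that $f_g\cap f_h=f$.

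The two lenses are then closed curves in the plane that meet only in the arc $\tg(f)$, so they do not cross each other along it. The $g$-lens joins $\tg$ at the start of this arc and continues along $\tg$ beyond its end. The $h$-lens arrives along $\tg$ and leaves it at the end of the arc. Thus if $g\tg$ arrives from the left, $h\tg$ must leave to the right, and vice versa. This says that $f$ is transverse.
\end{proof}

\begin{lmm}
\label{renew}
If $\delta$ is small enough, the following holds. If each $q_j$ is guarded by at least $k$ layers of $D$, then after four slides each $q_j$ is guarded by at least $3k/2$ layers.
\end{lmm}

\begin{proof}
Fix $j$. We first show that $D$ has at least $2k-O(\delta k)$ $j$-layers. The diagram $L(S_j)$ has $88k+O(e)$ edges. Call one of them {\em good} if it is $x_a\tg(f)$, where $f$ is a plain or transverse mixed edge of $D$ belonging to a leg of $a$. Consider an edge of $L(S_j)$ on $x_a\tg$ that starts at a regular crossing. The type of its initial passage is a letter of a leg of $a$. If the edge $f$ of $D$ starting there is not stray, then $f$ ends with a letter of the same leg, and so $x_a\tg(f)$ is the whole edge of $L(S_j)$. By Lemmas \ref{count}, \ref{order}, and \ref{edges}, all but $O(\delta k)$ edges of $L(S_j)$ are therefore good.

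By Lemma~\ref{seifert}, at least $24k-O(\delta k)$ Seifert circles of $L(S_j)$ consist of good edges. Different good edges project to different edges of $D$, so these circles project to distinct Seifert circles of $D$ of the same lengths. Suppose $\ell$ of them are layers. Give a good edge weight $1/2$ if it is plain and $1/44$ if it is mixed. By $(\dagger)$, each of our circles has weight at least $1$, except for the layers, which have weight $1/2$. By Lemma~\ref{edges}, at most $44k+O(e)$ good edges are plain, so the total weight is at most $22k+k+O(e)$. Hence
\[
24k-\frac\ell2\leq23k+O(\delta k),
\]
and $\ell\geq2k-O(\delta k)$, as claimed.

Now choose letters $g$ and $h$, one from each leg of $a_j$. Choose $i\neq j$, cut $S^1$ at $q_i$, and take $z$ from Lemma~\ref{order}. Every $j$-layer $\lambda$ has one edge with an end of type $g$ and one edge with an end of type $h$. The interval $I_{a_j}(\lambda)$ is a component of the complement of these two edges in $S^1$. Since $q_i$ is guarded, $\gamma(q_i)$ is not in the inside of $\lambda$, by Lemma~\ref{inside}(3). So $I_{a_j}(\lambda)$ is the interval between the two edges in the cut circle. Each passage is an end of edges of at most two layers, and $z$ lies on at most one layer. Hence $z\in I_{a_j}(\lambda)$ for all but $O(\delta k)$ of the $j$-layers $\lambda$.

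If $\delta$ is small enough, there are fewer than $k$ exceptions, and at least $3k/2$ layers that are not exceptions. So some layer that guards $q_j$ has $z\in I_{a_j}(\lambda)$, and we may slide $q_j$ to $z$. It is then guarded by at least $3k/2$ layers, and the other three points keep their guards. Do this for each $j$ in turn.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\delta\leq\frac12$ as in Lemma~\ref{renew}. Every diagram in an $e$-sequence from $D_0$ has at most $176k+2e$ crossings. We show by induction that it has an admissible marking in which each $q_j$ is guarded by at least $3k/2$ layers. This holds for $D_0$.

Suppose it holds for some term, and let $V$ be the disc of the next move. Each edge lies on just one Seifert circle, so $V$ meets at most $e\leq k/2$ layers. Thus each $q_j$ is guarded by at least $k$ layers that miss $V$. If $\gamma(q_j)\in V$, then the component of $\gamma^{-1}(V)$ containing $q_j$ lies in the open interval $I_{a_j}(\lambda)$ for each of these layers $\lambda$. Slide $q_j$ just beyond the end of that component. All of these layers still guard it.

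Now the move can be lifted. A layer that misses $V$ remains a layer and keeps its intervals $I_a(\lambda)$. So the next diagram has an admissible marking in which each $q_j$ is guarded by at least $k$ layers, and Lemma~\ref{renew} completes the induction.

Finally, take one letter $g$ from each of the $88$ inverse pairs, and add up twice the absolute values of the linking numbers of the links $L(\{1,g\})$. Computed in $D$, the sum is at most $c(D)$. Computed in $D_0$, it is at least $176k-c_0=c(D_0)-2c_0$.
\end{proof}

The conditions of Theorem~\ref{main} place no restriction on the knot type.

\begin{thrm}
\label{linear}
There is a constant $\varepsilon>0$ with the following property. For every knot type there is a constant $C$ such that, for all large $n$, the knot type has an $n$-crossing diagram from which no $\varepsilon n$-sequence reaches a diagram with fewer than $n-C$ crossings. In particular, every sequence of Reidemeister moves from this diagram to a minimal one passes through a diagram with more than $(1+\varepsilon)n$ crossings.
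\end{thrm}

\begin{proof}
Put a positive well of depth $k$ around the north pole of a sphere, and extend its legs across the equator. In the southern hemisphere continue them by the inverse braid, that is, by the same rows in the opposite order and with the opposite sign. The odd legs point toward the south pole. Near that pole, join each odd leg $p$ to the leg $p+5$. After renumbering, this is a negative well. The two wells form a single closed curve, since it visits the even legs in the order $0,10,20,\dots$ modulo $22$. The two walls cancel by \otwo-moves. Choose the crossings in the two inner discs so that the diagram left after this cancellation is descending. We obtain a diagram of the unknot.

Form the connected sum of two such diagrams and a fixed diagram of the given knot type, along edges outside the wells. The result has four wells $W_1,\dots,W_4$, and only the contents of the walls depend on $k$. Choose points $q_j$ mapping into the inner discs. Let $R$ be the covering with monodromies $(12),(12),(23),(23)$ about their images. Each $W_j$ contains just one critical value, so it lifts homeomorphically to $\Sigma$ away from the critical points, and hence to a disc $\widetilde W_j\subset U$. Choose $44$ elements $x_a\in G$ that freely generate a subgroup, and lift each arc $a$ of $W_j$ into $x_a^{-1}\widetilde W_j$.

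We must join these lifted arcs into a closed curve. Let $P$ be the complement in $S^2$ of the four critical values, and let $E\subset P$ be the complement of the interiors of the wells. The covering $F^{-1}(P)\to P$ is connected, since $F^{-1}(P)$ is the complement of a closed discrete set in $U$. The map $\pi_1(E)\to\pi_1(P)$ is onto, so $F^{-1}(E)$ is connected too. Consider in turn each segment of the diagram that runs in $E$ from one arc to the next. We can replace a short crossing-free piece of it by a generic path in $E$ with the same ends, so that the new segment has a lift joining the two lifted arcs. Make this path descending, and let it pass over everything already drawn. Such a replacement does not change the knot type, and it can be chosen independently of $k$.

We now have a marked diagram satisfying conditions (1) and (2) of Theorem~\ref{main}, with $176k+c_1$ crossings, where $c_1$ is independent of $k$. Given a large $n$, choose $k$ and add fewer than $176$ small kinks in $E$ so that there are exactly $n$ crossings. Then $c_0\leq c_1+175\leq\delta^2k$ and $n\leq177k$. Theorem~\ref{main} gives the result for any $\varepsilon\leq\delta^2/177$, with $C=2c_1+350$.
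\end{proof}

The lifted knot $L(\{1\})$ can also be used to tell such diagrams apart. There are only $2^{O(n)}$ knot diagrams with $n$ crossings \cite[Theorem 6.5]{CL}, so the next result is sharp apart from the constant.

\begin{thrm}
There is a constant $\varepsilon>0$ such that, for every knot type and all large $n$, there are at least $2^{\varepsilon n}$ diagrams of that type with $n$ crossings, no two of which are joined by an $\varepsilon n$-sequence.
\end{thrm}

\begin{proof}
We modify the preceding construction just before the arcs are lifted. Add a kink outside the wells. Its crossing is a rational tangle with fraction $1/1$. Apply to this tangle a word $\omega$ of full twists, each twisting either the two eastern ends or the two southern ends, with the handedness that changes the fraction $u/v$ to $(u+2v)/v$ or $u/(v+2u)$. Enclose the resulting tangle in a disc $W_5$. Follow it by the inverse twists. These form a pure braid on three strands, which we enclose in a second disc $W_6$. The knot type is unchanged.

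Lift both arcs of $W_5$ into one lift of $W_5$, and lift the three strands of $W_6$ into three different lifts of $W_6$. Join all the lifted arcs as before, with $E$ now the complement of the interiors of all six discs. The connecting paths can be chosen independently of $\omega$ and $k$. Let $m=\lfloor\delta^2n/1000\rfloor$, and let $\omega$ have length $m$ or $m+1$. For large $n$ we can choose one value of $k$, and add kinks, so that each resulting diagram $D_\omega$ has $n$ crossings, of which at most $\delta^2k$ lie outside the walls. Theorem~\ref{main} applies to every $D_\omega$.

The crossings in $W_6$ do not appear in $L(\{1\})$. So this diagram represents a knot $K_\omega$ obtained by inserting the rational tangle of $W_5$ into a tangle whose type is independent of $\omega$. By Conway's formula \cite{Co}, there are integers $\alpha$ and $\beta$, independent of $\omega$, such that $K_\omega$ has determinant $|\alpha u+\beta v|$, where $u/v$ is the fraction of the rational tangle. The determinant of a knot is odd, so we may assume by symmetry that $\alpha\neq0$.

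The $2^m$ words of length $m$ give distinct pairs $(u,v)$, since the larger of $u$ and $v$ reveals the last twist. The values of $\alpha u+\beta v$ before and after one more eastern twist determine $(u,v)$. So this linear form takes at least $2^{m/2}$ values on words of length $m$ or $m+1$. We can therefore select at least $2^{m/2-1}$ words for which the knots $K_\omega$ are distinct.

On the other hand, the markings of a given $n$-crossing diagram yield only $O(n^4)$ knot types $L(\{1\})$. Indeed, there are $O(n^4)$ ways to place the points $q_j$, up to isotopies that preserve the diagram. For each there are boundedly many coverings $R$ up to isomorphism, and at most three lifts of $\gamma$ to $\Sigma$ that miss the critical points. Each of these determines $\tg$ up to the action of $G$.

Let $\varepsilon\leq\delta^2/177$. Being joined by an $\varepsilon n$-sequence is an equivalence relation on $n$-crossing diagrams. If $D_\omega$ is equivalent to $D$, then by Theorem~\ref{main} some marking of $D$ yields $K_\omega$. So each equivalence class contains $O(n^4)$ of the selected diagrams. If $\varepsilon<\delta^2/2000$ and $n$ is large, they lie in at least $2^{\varepsilon n}$ classes.
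\end{proof}

\end{document}
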